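\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Assumptions}[theorem]{Assumptions}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\bigO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\win}{w^{\rm in}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{The KdV hierarchy at the gradient catastrophe:\\
universality without scattering theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

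\begin{abstract}
We give a short proof of the theorem of Claeys and Grava that, near a
generic gradient catastrophe, small dispersion solutions of the KdV
hierarchy are described by the pole-free solution of the ${\rm P_I^2}$
equation. We write down an approximate solution and compare it with the
true one by an energy estimate. No scattering theory is needed. The proof
applies to smooth initial data, which need not be analytic or negative, and
it improves the error in the expansion from $\bigO(\e^{5/7})$ to
$\bigO(\e^{6/7})$.
\end{abstract}

\section{Introduction}

Dubrovin \cite{Du} conjectured that Hamiltonian perturbations of
\begin{equation}\label{hopf}
v_t+a(v)v_x=0
\end{equation}
all resolve a generic gradient catastrophe by the same profile. Claeys and
Grava \cite{CG} established this for the KdV hierarchy and a class of
analytic initial data. Our aim is a simpler proof of their theorem.

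Let $D$ be a derivation. The Lenard polynomials $R_j[u]$ in
$u,Du,D^2u,\dots$ are defined by $R_0=1$, by $R_j[0]=0$ for $j\ge1$, and by
\begin{equation}\label{lenard}
K_j:=\frac{DR_{j+1}}{j+1}=\frac{\cL R_j}{4j+2},\qquad \cL=D^3+4uD+2(Du).
\end{equation}
With primes standing for $D$, the first ones are
\begin{align*}
&R_1=u,\qquad R_2=u^2+\tfrac13u'',\qquad
R_3=u^3+uu''+\tfrac12u'^2+\tfrac1{10}u^{(4)},\\
&R_4=u^4+2u^2u''+2uu'^2+\tfrac25uu^{(4)}+\tfrac45u'u'''+\tfrac35u''^2
+\tfrac1{35}u^{(6)}.
\end{align*}
The $m$-th equation of the hierarchy is obtained by taking $D=\e\partial_x$ in
\begin{equation}\label{kdv}
u_t+\partial_x\cA[u]=0,\qquad \cA=\frac{C_m}{m+1}R_{m+1},\qquad
C_m=(-1)^{m+1}\frac{2^m(2m+1)!!}{m!}.
\end{equation}
For $m=1$ this is $u_t+6uu_x+\e^2u_{xxx}=0$. For $\e=0$ it is (\ref{hopf})
with $a(v)=C_mv^m$.

We use the following classical facts \cite{Lax,Ma}. Each $R_j$ is a
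variational derivative. The linear part of $R_{j+1}$ is $c_jD^{2j}u$ with
$c_j>0$. Each of its nonlinear monomials contains an even number of
derivatives, at most $2j-2$ in total. Finally, for
$u\in H^\infty=\bigcap_sH^s(\R)$,
\begin{equation}\label{commute}
\int R_i[u]\,\partial_xR_j[u]\,dx=0,\qquad i,j\ge1.
\end{equation}

The solution of (\ref{hopf}) with data $u_0$ equals $u_0(\xi)$ on the
characteristic $x=\xi+ta(u_0(\xi))$. It is smooth for $t<t^c$, where
$1/t^c=\max\{-(a\circ u_0)'\}$. The profile expected at the breaking point
is a solution $U(X,T)$ of the ${\rm P_I^2}$ equation
\begin{equation}\label{PI2}
S:=X-TU+\tfrac16U^3+\tfrac1{24}(U_X^2+2UU_{XX})+\tfrac1{240}U_{XXXX}=0.
\end{equation}
It is the real solution without real poles, with $U\sim\mp(6|X|)^{1/3}$ as
$X\to\pm\infty$, constructed by Claeys and Vanlessen \cite{CV}. We recall
its definition in Section \ref{sec:RH}.

The conjecture was proved for $m=1$ in \cite{CG0} and for all $m$ in
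\cite{CG}. Degenerate catastrophes for $m=1$ were treated in \cite{Cl}.
These proofs start from the inverse scattering transform and insert complex
WKB asymptotics for the reflection coefficient \cite{Ra}. They then carry
out a steepest descent analysis as in \cite{DVZ}, with a $G$-function,
lenses, and outer and local parametrices. For generalized KdV equations,
Masoero and Raimondo \cite{MR1} obtained expansions by PDE methods, at times
strictly before $t^c$.

\subsection{Statement of results}

Throughout, $u=u(x,t,\e)$ is the solution of (\ref{kdv}) in
$C([0,\infty);H^\infty)$ with $u(x,0,\e)=u_0(x)$. It exists and is unique by
\cite{KP} and the conservation laws. We write $v$ for the solution of
(\ref{hopf}) with the same data.

\begin{Assumptions}\label{ass}\
\begin{itemize}
\item[(a)] $u_0\in H^\infty$ is real.
\item[(b)] The function $-(a\circ u_0)'$ attains its maximum $1/t^c>0$ at a
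single point $\xi^c$, and $u_0'(\xi^c)<0$. We put $u^c=u_0(\xi^c)$ and
$x^c=\xi^c+t^ca(u^c)$.
\item[(c)] Let $f$ be the inverse of $u_0$ near $\xi^c$ and let
$F(s;x,t)=-x+a(s)t+f(s)$. Then $k:=-F'''(u^c;x^c,t^c)\ne0$, where primes
denote $s$-derivatives.
\end{itemize}
\end{Assumptions}

By (b) we have $a'(u^c)>0$. Moreover, at $(x^c,t^c)$ the function $F'$ is
nonpositive and vanishes at $u^c$. Hence $F=F'=F''=0$ at $(u^c;x^c,t^c)$,
and $k>0$.

\begin{theorem}\label{thm1}
Assume only {\rm(a)}, and let $t_*<t^c$. Then $u=v+\bigO(\e^2)$ as $\e\to0$,
uniformly on $\R\times[0,t_*]$.
\end{theorem}

For the main result we introduce
\begin{equation}\label{XT}
\mu=\Big(\frac{\e}{8k}\Big)^{2/7},\qquad
X=\frac{x-x^c-a(u^c)(t-t^c)}{8k\mu^3},\qquad
T=\frac{2a'(u^c)(t-t^c)}{8k\mu^2},
\end{equation}
and the following functions of $(X,T)$:
\begin{align*}
&Q=\tfrac1{240}U_XU_{XXX}-\tfrac1{480}U_{XX}^2+XU-\tfrac12TU^2
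+\tfrac1{24}U^4+\tfrac1{24}UU_X^2,\\
&\Phi_1=QU_X+U_{XX}+4U^2-3XU_T,\qquad
\Phi_2=2U_XQ_T+4UU_T+\tfrac12U_{XXT}.
\end{align*}

\begin{theorem}\label{thm2}
Let Assumptions \ref{ass} hold, let $B>0$, and write
$F_4=F^{(4)}(u^c;x^c,t^c)$. As $\e\to0$, uniformly for $|X|,|T|\le B$,
\begin{equation}\label{main}
u=u^c+2\mu U+\mu^2\left[\frac{4F_4}{63k}\,\Phi_1
+T\left(\frac{2a''(u^c)}{5a'(u^c)}+\frac{2F_4}{21k}\right)\Phi_2\right]
+\bigO(\e^{6/7}).
\end{equation}
\end{theorem}

\begin{remark}
These statements contain Theorems 1.2 and 1.4 of \cite{CG}. There $u_0$ is
negative, has a single hump, and is analytic and decaying in a complex
domain. Cauchy's estimates then give (a). Negativity gives $a'(u_0)>0$, and
so $u_0'(\xi^c)<0$. That the first breaking point is unique is presupposed
in \cite{CG}: Section 3.3 of that paper uses that $F'<0$ away from $u^c$.
Condition (c) is their genericity condition. For negative data
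$a''(u^c)/a'(u^c)=(m-1)/u^c$, and (\ref{main}) is their expansion, with the
error $\bigO(\e^{5/7})$ improved.
\end{remark}

The idea of the proof is as follows. The function $U$ belongs to a family of
exact solutions $\cU(P)$ of the hierarchy, indexed by polynomials $P$.
Taking for $P$ a Taylor polynomial of $-F/\e$, we obtain a function $w$ that
solves the Cauchy problem up to an arbitrary power of $\e$. A scaling
argument gives $|w_x|\le C(|t-t^c|+\e^{4/7})^{-1}$. The time integral of
this bound is $\bigO(|\log\e|)$, so an energy estimate for $u-w$ loses only
a fixed power of $\e$. Formula (\ref{main}) is then the first order Taylor
expansion of $\cU$.

Several ingredients are borrowed. The energy estimate is the relative
entropy method of Dafermos and DiPerna \cite{Da,DP}, applied to a coercive
combination of KdV integrals of the kind used by Lax \cite{Lax}. The
strategy of beating a polynomial loss by an accurate approximation is known
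for viscous shock formation; see Il'in \cite{Il} and Chaturvedi and Graham
\cite{ChG}. The family $\cU(P)$ and its Lax pairs appear in \cite{Cl}.
Correcting $f$ order by order to fit the initial data is done in \cite{MR2}
for Dubrovin's string equation \cite{Du}. Besides the facts recalled above,
we quote only the small-norm theorem for Riemann-Hilbert (RH) problems and
the solvability of the two RH problems that define the Airy parametrix and
$U$.

\section{Riemann-Hilbert problem for the model solutions}\label{sec:RH}

To a real polynomial $P(s)=\sum p_js^j$ we attach the phase
\[
\theta_P(\zeta)=\frac12\int_0^\zeta\frac{P(s)\,ds}{\sqrt{\zeta-s}}
=\sum_j\beta_jp_j\zeta^{j+1/2},\qquad \beta_j=\frac{(2j)!!}{(2j+1)!!},
\]
with principal branches. Let $\Gamma$ consist of the rays $\Gamma_1=\R_+$,
$\Gamma_2=e^{6\pi i/7}\R_+$, $\Gamma_3=\R_-$ and
$\Gamma_4=e^{-6\pi i/7}\R_+$, oriented from left to right. In expressions
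such as $\pm\Re\theta_P$, the upper sign refers to $\Gamma_1$ and the lower
sign to $\Gamma_2\cup\Gamma_4$.

We call $P$ \emph{admissible} if its leading term contributes positively to
$\pm\Re\theta_P$ on these three rays. This is never so in degrees $0$ and
$2$. It is so if the leading coefficient is positive and the degree is $1$
or is some $N\equiv3\pmod7$. In the latter case
$\pm\Re\zeta^{N+1/2}=|\zeta|^{N+1/2}$. For admissible $P$ we consider the
following problem.

\subsubsection*{RH problem for $\Psi=\Psi_P$}
\begin{itemize}
\item[(a)] $\Psi$ is a $2\times2$ matrix function, analytic off $\Gamma$ and
bounded near $0$.
\item[(b)] The jump $\Psi_-^{-1}\Psi_+$ equals
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ on $\Gamma_1$,
$\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ on
$\Gamma_2\cup\Gamma_4$, and
$\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ on $\Gamma_3$.
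\item[(c)] $\Psi=Z(\zeta)\,\zeta^{-\sigma_3/4}Ve^{-\theta_P\sigma_3}$, where
$V=\frac1{\sqrt2}\left(\begin{smallmatrix}1&1\\-1&1\end{smallmatrix}\right)
e^{-\pi i\sigma_3/4}$ and $Z$ has an asymptotic series $I+A/\zeta+\cdots$ in
powers of $1/\zeta$ as $\zeta\to\infty$.
\end{itemize}
A solution is unique and has determinant $1$, by Liouville's theorem. The
matrix $A$ is real, by Schwarz reflection. We define
$\cU(P)=4A_{11}-2A_{12}^2$, so that
\begin{equation}\label{g}
g(\zeta):=2\zeta^{1/2}\Psi_{11}\Psi_{12}=Z_{11}^2-\zeta Z_{12}^2
=1+\frac{\cU(P)}{2\zeta}+\cdots.
\end{equation}
We quote two facts from \cite[Theorem 1.1 and Section 2]{CV}. For $P=s$, the
problem is solved by Airy functions, and $\cU(P)=0$. For
\begin{equation}\label{cubic}
P=P_{X,T}:=X-\tfrac12Ts+\tfrac1{48}s^3,\qquad X,T\in\R,
\end{equation}
the problem is solvable, and $U:=\frac12\cU(P_{X,T})$ is the solution of
(\ref{PI2}) described in the introduction.

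The first lemma says that $\cU(P)$ transforms like a root of $P$.

\begin{lemma}\label{lem:cov}
Let $\tilde P(s)=\nu^{1/2}P(b+\nu s)$ with $b\in\R$ and $\nu>0$. If $\Psi_P$
exists, then so does $\Psi_{\tilde P}$, and $\cU(P)=b+\nu\,\cU(\tilde P)$.
\end{lemma}

\begin{proof}
The jumps are constant and their cyclic product is $I$. So $\Psi_P$ extends
from each sector to an entire function, and the vertex of $\Gamma$ can be
moved to $b$. Condition (c) survives, because $e^{2\theta_P}$ decays
exponentially in the strips swept by $\Gamma_2$ and $\Gamma_4$. Next,
\[
\theta_P(b+\nu\zeta)=\theta_{\tilde P}(\zeta)+\vartheta(\zeta),\qquad
\vartheta(\zeta)=\frac12\int_0^b\frac{P(s)\,ds}{\sqrt{b+\nu\zeta-s}},
\]
and $\zeta^{1/2}\vartheta$ is analytic at infinity. Since
\begin{equation}\label{conj}
\zeta^{-\sigma_3/4}V\sigma_3V^{-1}\zeta^{\sigma_3/4}
=-\zeta^{-1/2}\begin{pmatrix}0&1\\\zeta&0\end{pmatrix},
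\end{equation}
the factor $e^{-\vartheta\sigma_3}$ can be moved to the left of
$\zeta^{-\sigma_3/4}V$. There it becomes analytic at infinity, with a
unipotent lower triangular limit. Hence
$\Psi_{\tilde P}(\zeta)=E\,\Psi_P(b+\nu\zeta)$ for a constant matrix $E$
with first row $(\nu^{1/4},0)$. This gives
$g_{\tilde P}(\zeta)=(1+b/\nu\zeta)^{-1/2}g_P(b+\nu\zeta)$. Now compare the
coefficients of $1/\zeta$.
\end{proof}

Consequently $\Psi_P$ exists for all admissible $P$ of degree $1$ or $3$, and
\begin{equation}\label{linear}
\cU(p_0+p_1s)=-p_0/p_1.
\end{equation}
Let $\cP^N_M$ be the set of real polynomials of degree at most $N$ such that
\[
|p_j|\le M\ \text{ for all }j,\qquad
\pm\Re\theta_P(\zeta)\ge|\zeta|/M-M\ \text{ on }\Gamma_1\cup\Gamma_2\cup\Gamma_4.
\]
This set is compact and convex. Its elements are admissible, because
$\cos((j+\frac12)\frac{6\pi}7)\ne0$ for all integers $j$.

\begin{proposition}\label{prop:model}
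Let $3<N\equiv3\pmod7$ and $M\ge1$. Then $\Psi_P$ exists for all $P$ in a
neighborhood of $\cP^3_M$ in $\cP^N_M$. The function $\cU$ is smooth at the
polynomials of degree $N$ in this neighborhood, and each of its derivatives
extends to a bounded continuous function on the whole neighborhood. Moreover,
\begin{equation}\label{flows}
\frac{\partial\cU}{\partial p_j}=K_j[\cU],\qquad
D=\frac{\partial}{\partial p_0},\qquad 0\le j\le N.
\end{equation}
These identities also hold at the images of those polynomials of degree $N$
under the maps of Lemma \ref{lem:cov}.
\end{proposition}

\begin{proof}
Fix $P_0\in\cP^3_M$, and write $Y_P=\Psi_Pe^{\theta_P\sigma_3}$. For
$P\in\cP^N_{2M}$ we look for $Y_P$ in the form $\mathcal RY_{P_0}$, with
$\mathcal R(\infty)=I$. Then $\mathcal R$ has no jump on $\Gamma_3$. On the
other rays its jump is
\[
I+\big(e^{\mp2\theta_P}-e^{\mp2\theta_{P_0}}\big)\mathcal M(\zeta),
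\]
where $\mathcal M=\bigO(1+|\zeta|^{1/2})$ does not depend on $P$. This jump
is H\"older continuous, equals $I$ at the origin, and is
$I+\bigO(|P-P_0|e^{-|\zeta|/2M})$. Its derivatives in $P$ also decay
exponentially, uniformly in $P$.

The small-norm theorem \cite[Section 7]{DKMVZ} states that a normalized RH
problem whose jump is close enough to $I$ in $L^2\cap L^\infty$ is solved by
the Neumann series of its singular integral equation. It applies for $P$
near $P_0$. The series, and the resulting expansion of $\mathcal R$ at
infinity, can be differentiated in $P$ term by term. The polynomials of
degree $N$ are dense in $\cP^N_M$ and are interior points of $\cP^N_{2M}$.
Since $\cP^3_M$ is compact, the first two assertions follow.

The rest is the usual Lax pair argument. It works wherever $\Psi_P$ depends
smoothly on $P$, and (\ref{flows}) then extends by continuity. The matrix
$(\partial_{p_j}\Psi)\Psi^{-1}$ is entire. By (c) and (\ref{conj}), it is
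the polynomial part of
$\beta_j\zeta^jZ\left(\begin{smallmatrix}0&1\\\zeta&0\end{smallmatrix}\right)Z^{-1}$.
Its $(1,2)$ entry is therefore the polynomial part $\pi_j$ of
$\beta_j\zeta^jg$.

For $j=0$, this shows that $\psi=\Psi_{11}$ and $\psi=\Psi_{12}$ solve
$D^2\psi=(\zeta-q)\psi$, with Wronskian $1$ and with $q$ independent of
$\zeta$. Hence
\[
2gD^2g-(Dg)^2=4(\zeta-q)g^2-4\zeta.
\]
This relation determines the coefficients of $g\sim\sum g_l\zeta^{-l}$ as
differential polynomials in $q$, without constant term for $l\ge1$. In
particular $g_1=q/2$, so that $q=\cU$. Differentiating the relation gives
$\cL g=4\zeta Dg$, and (\ref{lenard}) then yields $\beta_lg_l=R_l/(2l+1)$.

For general $j$ we have $\partial_{p_j}\psi=\pi_jD\psi+\alpha_j\psi$ for
some $\alpha_j$. Compatibility with $D^2\psi=(\zeta-q)\psi$ means that
$2D\alpha_j=-D^2\pi_j$ and $2\partial_{p_j}q=\cL\pi_j-4\zeta D\pi_j$. At
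$\zeta=0$ the last identity reads $\partial_{p_j}q=\cL R_j/(4j+2)=K_j$.
\end{proof}

\section{Approximate solutions as $\e\to0$}\label{sec:approx}

In this section $D=\e\partial_x$ and $h=\e^{2/3}$. The \emph{residual} of a
function $w$ is $r[w]=w_t+\partial_x\cA[w]$. Sections \ref{sec:stab} and
\ref{sec:transport} contain two general lemmas, which already suffice for
Theorem \ref{thm1}. The remaining subsections construct an approximate
solution that passes through the catastrophe.

\subsection{The energy estimate}\label{sec:stab}

Let $\ell=2m$ and $\|z\|_j^2=\sum_{i\le j}\|D^iz\|_{L^2}^2$.

\begin{lemma}\label{lem:stab}
Let $w\in C^1([0,t_*];H^\infty)$ satisfy $|D^jw|\le M_0$ for $j\le2\ell$,
and put $\Lambda(t)=1+\max_{j\le2\ell}\|D^jw_x(t)\|_\infty$. There is a
constant $C=C(m,M_0)$ with the following property. If
\[
\mathcal N:=C\Big(\|w(0)-u_0\|_\ell+\sup_t\|r[w]\|_{2\ell}\Big)
\exp\Big(C\int_0^{t_*}\Lambda\,dt\Big)<\e^{1/2},
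\]
then $|u-w|\le\e^{-1/2}\mathcal N$ on $\R\times[0,t_*]$.
\end{lemma}

\begin{proof}
Let $z=u-w$. We work on a time interval on which $\|z\|_\ell\le\e^{1/2}$.
Sobolev's inequality $\|y\|_\infty\le\e^{-1/2}\|y\|_1$ then gives
$|D^jz|\le1$ for $j<\ell$.

Let $\mathcal H$ be the functional with variational derivative
$\cB[u]=\lambda u+c_\ell^{-1}R_{\ell+1}[u]$. Its density is
$\frac\lambda2u^2+\frac12(D^\ell u)^2$ plus monomials of higher degree that
contain at most $2\ell-2$ derivatives in total. After integrating by parts,
no factor in these monomials carries more than $\ell-1$ derivatives. With
$\langle\cdot,\cdot\rangle$ the $L^2$ product, it follows that
\[
\cE:=\mathcal H(u)-\mathcal H(w)-\langle\cB[w],z\rangle
=\tfrac\lambda2\|z\|_0^2+\tfrac12\|D^\ell z\|_0^2+\bigO(\|z\|_{\ell-1}^2).
\]
The implied constant depends only on $m$ and $M_0$. By interpolation, we can
fix $\lambda=\lambda(m,M_0)$ so that $\cE$ is comparable to $\|z\|_\ell^2$.

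Write $\cA'$ and $\cB'$ for the linearizations at $w$; the operator $\cB'$
is symmetric. By (\ref{commute}), $\mathcal H(u)$ is constant in time, so
\[
\dot\cE=-\langle\cB[w],u_t\rangle-\langle w_t,\cB'z\rangle.
\]
Also by (\ref{commute}), $\langle\partial_x\cB[w],\cA[w]\rangle=0$ for every
$w$. Linearizing this identity gives
$\langle\partial_x\cB[w],\cA'z\rangle=\langle\partial_x\cA[w],\cB'z\rangle$.
We substitute $u_t=-\partial_x\cA[u]$ and $w_t=r[w]-\partial_x\cA[w]$, and
obtain
\[
\dot\cE=-\big\langle\partial_x\cB[w],\,\cA[u]-\cA[w]-\cA'z\big\rangle
-\langle\cB'r[w],z\rangle.
\]
Here $|\partial_x\cB[w]|\le C\Lambda$. Every monomial of
$\cA[u]-\cA[w]-\cA'z$ contains at least two factors $D^jz$, and all its
factors carry at most $2m-2<\ell$ derivatives. Therefore
$\dot\cE\le C\Lambda\cE+\|r[w]\|_{2\ell}^2$. Gronwall's lemma gives
$\|z\|_\ell\le\mathcal N<\e^{1/2}$. By continuity this bound persists up to
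$t_*$, and Sobolev's inequality concludes the proof.
\end{proof}

\subsection{Corrections along regular characteristics}\label{sec:transport}

Let $\Omega\subset\R\times[0,t_*]$ be a closed union of characteristics,
near which they do not cross and $\partial x/\partial\xi$ is bounded below
by a positive constant. In the next lemma, the $\bigO$-estimates hold in
every Sobolev norm in $x$, uniformly in $t$.

\begin{lemma}\label{lem:transport}
Suppose that $w-v=\bigO(h)$ on $\Omega$ and that $r[w]=r_0+r_1$, where $r_1$
is smooth, supported in $\Omega$, and $\bigO(h^i)$ for some $i\ge1$. For
every $n$ there is a function $\varphi=\bigO(h^i)$, supported in $\Omega$
and vanishing at $t=0$, such that $r[w+\varphi]=r_0+\bigO(h^n)$.
\end{lemma}

\begin{proof}
Solve $\varphi_t+(a(v)\varphi)_x=-r_1$, $\varphi|_{t=0}=0$, by integrating
along characteristics. Then $\varphi=\bigO(h^i)$ is supported in $\Omega$,
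and
\[
r[w+\varphi]=r_0+\partial_x\big(\cA[w+\varphi]-\cA[w]-a(v)\varphi\big).
\]
The last term is supported in $\Omega$. It is $\bigO(h^{i+1})$, because
$\cA[w]$ is a primitive of $a$ evaluated at $w$, plus terms carrying a
factor $\e^2$. Repeat this step until the exponent reaches $n$.
\end{proof}

\subsection{The base point}\label{sec:base}

From now on Assumptions \ref{ass} hold, $B$ is fixed, and
$t_*=t^c+\bigO(\e^{4/7})$ is the time at which $T=B$. The letters $c,C,M$
denote positive constants that depend only on $m$, $u_0$ and $B$. The
constants in $\bigO(\cdot)$, and how small $\e$ has to be, may also depend
on the integers $n$ and $N$ chosen below. This distinction matters, because
the loss in Lemma \ref{lem:stab} must not depend on $n$.

We have $F'(s;x,t)=F'(s;x^c,t^c)-(t^c-t)a'(s)$. Hence, for $s$ in a fixed
small interval $J$ around $u^c$ and for $0\le t\le t_*$,
\begin{equation}\label{Delta}
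|F'|\le C\Delta,\qquad -F'\ge c\Delta-C\e^{4/7},\qquad
\Delta(s,t):=|t^c-t|+(s-u^c)^2+\e^{4/7}.
\end{equation}
For small $\delta>0$, let
\[
\cT_\delta=\{(x,t):\ 0\le t\le t_*,\ F(u^c+\delta;x,t)\le0\le F(u^c-\delta;x,t)\}.
\]
This is a tube around the critical characteristic, bounded by two other
characteristics. At each of its points, $F$ has a zero in
$[u^c-\delta,u^c+\delta]$. We need a smooth substitute for this zero.

Let $s\in J$ be any zero of $F$, and note that $F(u^c;x,t)=-8k\mu^3X$.
Integrating (\ref{Delta}) between $u^c$ and $s$ shows that $(X,T)$ stays
bounded if and only if $\e^{-4/7}\Delta(s,t)$ does. So there is a $B'\ge B$
such that, outside the square $|X|,|T|\le B'$, every zero satisfies
$-F'\ge\e^{4/7}$. There the zero is unique. It is the value $v(x,t)$ carried
by the characteristics, and its derivatives of order $l$ are
$\bigO(\e^{-2l})$.

Fix a smooth, compactly supported function $\chi(X,T)$ with values in
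$[0,1]$ that equals $1$ near this square. We define
\[
b(x,t)=\chi u^c+(1-\chi)v.
\]
Then $b$ is smooth on $\cT_\delta$, and
\begin{equation}\label{b}
|b-u^c|\le\delta,\qquad |F(b;x,t)|\le C\e^{6/7},\qquad
\partial_{x,t}^{\,l}b=\bigO(\e^{-2l}).
\end{equation}
Furthermore, $b=u^c$ for $|X|,|T|\le B$, and $b=v$ wherever
$\Delta(b,t)\ge C\e^{4/7}$.

\subsection{The local solution}\label{sec:local}

Fix $n\ge4$, and a large integer $N>\max(m,4)$ with $N\equiv3\pmod7$. Put
\[
G(s)=-F(s;x,t)-\sum_{i=3}^{n-1}h^if_i(s),\qquad
G_b(s)=\sum_{j<N}\frac{G^{(j)}(b)}{j!}(s-b)^j+\kappa(s-b)^N.
\]
The smooth functions $f_i$ will be chosen in Section \ref{sec:glue}. They
change $G$ only by $\bigO(\e^2)$. The local solution will be $\cU(G_b/\e)$,
with $b=b(x,t)$. To control it, we rescale:
\begin{equation}\label{rescale}
\Delta=\Delta(b,t),\qquad \nu=(\e/\Delta)^{2/3},\qquad
P(s)=\e^{-1}\nu^{1/2}G_b(b+\nu s).
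\end{equation}
Note that $\nu\le\e^{2/7}$ and $\nu^2\le\Delta$.

\begin{lemma}\label{lem:scale}
There is a constant $M$, and for each $N$ there are $\delta,\kappa>0$
independent of the $f_i$, such that $P\in\cP^N_M$ on $\cT_\delta$ for all
small $\e$. The distance from $P$ to $\cP^3_M$ tends to $0$ uniformly as
$\e\to0$.
\end{lemma}

\begin{proof}
Let $\tau=t^c-t$ and $y=b-u^c$. The coefficients of $P$ are
$p_j=\nu^{j-1}G_b^{(j)}(b)/(j!\,\Delta)$. By (\ref{b}) we have
$|p_0|=\e^{-1}\nu^{1/2}|G(b)|\le C$. Since $|G'(b)|\le C\Delta$ and
$|G''(b)|\le C\Delta^{1/2}$, the coefficients $p_1,p_2,p_3$ are also at most
$C$ in size. For $j\ge4$ we have $p_j=\bigO(\nu)$.

It remains to bound $\pm\Re\theta_P$ from below. With $z=\nu\zeta$,
\[
\e\,\theta_P(\zeta)=G(b)z^{1/2}+\Theta(z),\qquad
\Theta(z)=\int_0^zG_b'(b+s)\sqrt{z-s}\,ds.
\]
For complex $|s|\le\delta$ and small $\e$, Taylor's formula gives
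\[
G_b'(b+s)=a'(u^c)\tau+\tfrac k2(y+s)^2+N\kappa s^{N-1}+e(s),\qquad
|e(s)|\le C_N\delta\,(\Delta+|s|^2),
\]
where $C_N$ depends only on $N$, $m$ and $u_0$. The three explicit terms
contribute
\[
\tfrac23a'(u^c)\tau z^{3/2}+\tfrac k{105}z^{3/2}(35y^2+28yz+8z^2)
+\kappa\beta_Nz^{N+1/2}
\]
to $\Theta$. Taking $\pm\Re$ of the middle term gives
$\frac k{105}|z|^{3/2}$ times
\begin{align*}
&35y^2+28y|z|+8|z|^2&&\text{on }\Gamma_1,\\
&35\cos(\tfrac{2\pi}7)\,y^2-28\cos(\tfrac\pi7)\,y|z|+8|z|^2
&&\text{on }\Gamma_2\cup\Gamma_4.
\end{align*}
Both quadratic forms are positive definite, the second because
$7\cos^2\frac\pi7<5.7<6.2<10\cos\frac{2\pi}7$. Recall also that
$\tau\ge|\tau|-C\e^{4/7}$. If we choose $\delta$ so that $C_N\delta$ is
small, we get
\begin{equation}\label{Theta}
\pm\Re\Theta(z)\ge|z|^{3/2}\big(c\Delta+c|z|^2-C\e^{4/7}\big)
\end{equation}
for $|z|\le\delta$, whatever the value of $\kappa>0$. For $|z|\ge\delta$,
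the term $\kappa\beta_N|z|^{N+1/2}$ dominates all the others once $\kappa$
is large. So (\ref{Theta}) holds for all $z$ on the three rays.

Now divide by $\e=\nu^{3/2}\Delta$. With $\rho=\e^{4/7}/\Delta\in(0,1]$ we
have $\nu^2/\Delta=\rho^{7/3}$, and thus
\[
\pm\Re\theta_P(\zeta)\ge|\zeta|^{3/2}\big(c+c\rho^{7/3}|\zeta|^2-C\rho\big)
-C|\zeta|^{1/2}.
\]
The bracket is at least $c/2$ if $\rho\le c/2C$. For the other values of
$\rho$, it is at least $c/2$ once $|\zeta|$ exceeds a fixed constant. Hence
$P\in\cP^N_M$ with $M$ independent of $N$. As $\e\to0$, every limit point of
these polynomials lies in $\cP^N_M$ and has degree at most $3$. Compactness
gives the last assertion.
\end{proof}

By Lemmas \ref{lem:cov} and \ref{lem:scale} and Proposition
\ref{prop:model}, we may define on $\cT_\delta$
\begin{equation}\label{win}
W(x,t,b)=\cU(G_b/\e),\qquad \win(x,t)=W(x,t,b(x,t))=b+\nu\,\cU(P).
\end{equation}
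Since $N>m$, the polynomial $G_b(s)$ equals $x-tC_ms^m$ plus a polynomial
that is independent of $x$ and $t$. So (\ref{flows}) says that, for fixed
$b$, the function $W$ solves (\ref{kdv}) exactly.

The motion of $b$ has a negligible effect. To see this near a given point,
freeze the values $b_0,\nu$ used there in (\ref{rescale}), and write
\[
W(x,t,b)=b_0+\nu\,\cU\big(\e^{-1}\nu^{1/2}G_b(b_0+\nu\,\cdot)\big).
\]
The argument of $\cU$ is affine in $(x,t)$, with derivatives
$\bigO(\e^{-1})$. Because
\[
\partial_bG_b(s)=\Big(\frac{G^{(N)}(b)}{(N-1)!}-N\kappa\Big)(s-b)^{N-1},
\]
the $l$-th derivative of this argument in $b$ is $\bigO(\e^{-1}\nu^{N-l})$
at $b=b_0$, for $1\le l\le N$. The derivatives of $\cU$ are bounded. By the
chain rule and (\ref{b}), the derivatives of $\win$ of order at most $l$
therefore differ from those of $W$ at fixed $b$ by $\bigO(\e^{2N/7-4l})$. We
need this for $l=6m+1$. Taking $N$ large enough in terms of $n$ and $m$, we
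obtain
\begin{equation}\label{res}
D^jr[\win]=\bigO(h^n)\quad\text{on }\cT_\delta,\qquad j\le2\ell.
\end{equation}

At fixed $b$ we also have
$D^jW_x=\nu^{j/2}\Delta^{-1}(\partial_{p_0}^{j+1}\cU)(P)$. By the last
assertion of Lemma \ref{lem:scale}, for small $\e$ the final factor is at
most $1+\max_{\cP^3_M}|\partial_{p_0}^{j+1}\cU|$ in size. This number does
not depend on $N$. Hence
\begin{equation}\label{grad}
|D^j\win_x|\le\frac{C}{|t-t^c|+\e^{4/7}}\quad\text{on }\cT_\delta,\qquad
j\le2\ell.
\end{equation}

\subsection{Initial data and gluing}\label{sec:glue}

Consider a part of $\cT_\delta$ on which $\Delta$ is bounded away from $0$.
There $b=v$, and $\nu$ is comparable to $h$. We may rescale by $h$ instead
of $\nu$, since a bounded dilation preserves the rays and only changes $M$.
As $F(v;x,t)=0$, this gives
\begin{equation}\label{regular}
\win=v+h\,\cU(\tilde P),\qquad
\tilde P(s)=-\sum_{i=3}^{n-1}h^{i-1}f_i(v)+G'(v)s+\tfrac12hG''(v)s^2+\cdots.
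\end{equation}
The coefficients of $\tilde P$ are smooth in $(v,t,h)$. So in this region
$\win-v$ and all its derivatives are $\bigO(h)$.

In particular (\ref{regular}) holds at $t=0$, where $v=u_0$. There
$\win-u_0$ is smooth in $(v,h)$ up to $h=0$, and
$\tilde P|_{h=0}=-f'(v)s$. By (\ref{linear}) and (\ref{flows}), at this
polynomial we have
\[
\cU=0,\qquad \partial_{p_0}\cU=1/f'(v),\qquad
\partial_{p_2}\cU=\tfrac13DR_3[\cU]=0.
\]
Thus the Taylor series of $\win-u_0$ in $h$ starts at $h^3$. For $3\le i<n$,
the coefficient of $h^i$ is $-f_i(v)/f'(v)$ plus a smooth function of $v$
determined by $f_3,\dots,f_{i-1}$. We choose $f_3,\dots,f_{n-1}$ in turn to
make these coefficients vanish. Then
\begin{equation}\label{init}
\win(x,0)-u_0(x)=\bigO(h^n),\quad\text{together with all $x$-derivatives.}
\end{equation}

Let $\Omega$ be the closure of $(\R\times[0,t_*])\setminus\cT_{\delta/2}$.
For small $\e$, Assumption \ref{ass}(b) ensures that $\Omega$ is as in
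Section \ref{sec:transport}. Take a smooth cutoff $\eta(x,t)$, independent
of $\e$, that equals $1$ on $\cT_{\delta/2}$ and vanishes outside
$\cT_{3\delta/4}$. Put
\[
w_0=\eta\win+(1-\eta)v.
\]
By (\ref{regular}), $w_0-v=\bigO(h)$ on $\Omega$, and
$r[w_0]=\eta\,r[\win]+r_1$ with $r_1=\bigO(h)$ supported in $\Omega$. Both
estimates hold in every Sobolev norm. Lemma \ref{lem:transport} now provides
$w=w_0+\varphi$, which equals $\win$ on $\cT_{\delta/2}$. By (\ref{res}),
(\ref{grad}) and (\ref{init}), it satisfies
\begin{equation}\label{final}
\|w(0)-u_0\|_\ell+\sup_t\|r[w]\|_{2\ell}=\bigO(h^n),\qquad
\Lambda(t)\le\frac C{|t-t^c|+\e^{4/7}}+\bigO(1).
\end{equation}

\section{Proof of the results}

\subsection{Proof of Theorem \ref{thm1}}

On $\Omega=\R\times[0,t_*]$ we have $r[v]=\bigO(\e^2)=\bigO(h^3)$. Lemma
\ref{lem:transport} with $n=4$ gives $w=v+\bigO(\e^2)$ with $w(0)=u_0$ and
$r[w]=\bigO(\e^{8/3})$. Here $\Lambda$ is bounded. So Lemma \ref{lem:stab}
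yields $u-w=\bigO(\e^{8/3-1/2})=o(\e^2)$. \qed

\subsection{Proof of Theorem \ref{thm2}}

Let $w$ be the function constructed in Section \ref{sec:glue}. For small
$\e$ we have $|w|\le\|u_0\|_\infty+1$, and $|D^jw|\le\e\Lambda\le1$ for
$1\le j\le2\ell$. By (\ref{final}), $\int_0^{t_*}\Lambda\,dt\le C|\log\e|$.
None of these constants depends on $n$. For $n$ large, Lemma \ref{lem:stab}
therefore applies and gives $u-w=\bigO(\e^{2n/3-C})$. We fix $n$ so that
\begin{equation}\label{close}
u-w=\bigO(\e)\quad\text{on }\R\times[0,t_*].
\end{equation}

Now let $|X|,|T|\le B$. Then $w=\win$ and $b=u^c$, and $\nu$ is comparable
to $\mu$. Rescaling by $\mu$, and using $\e^{-1}\mu^{1/2}=1/(8k\mu^3)$, we
find that $w=u^c+\mu\,\cU(\hat P)$, where
\[
\hat P(s)=\frac{G_{u^c}(u^c+\mu s)}{8k\mu^3}
=P_{X,T}(s)-\mu\Big(\frac{a''(u^c)T}{4a'(u^c)}\,s^2
+\frac{F_4}{192k}\,s^4\Big)+\bigO(\mu^2)
\]
coefficientwise. Both $\hat P$ and $P_{X,T}$ lie in a fixed convex set
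$\cP^N_{M'}$. So Proposition \ref{prop:model} allows us to apply Taylor's
formula on the segment between them. With (\ref{flows}) and (\ref{close}),
we obtain
\begin{equation}\label{taylor}
u=u^c+2\mu U-\mu^2\Big(\frac{a''(u^c)T}{4a'(u^c)}\,K_2
+\frac{F_4}{192k}\,K_4\Big)+\bigO(\mu^3).
\end{equation}
From here on, $R_j$, $K_j$ and $\cL$ are evaluated at $2U$, with
$D=\partial_X$.

It remains to express $K_2$ and $K_4$ through $\Phi_1$ and $\Phi_2$. The
case $j=1$ of (\ref{flows}) reads $U_T=-UU_X-\frac1{12}U_{XXX}$. Using this
and the definitions of $S$ and $Q$, one verifies the following identities by
expanding both sides:
\begin{align*}
&Q_X-U=U_XS,\\
&Q_T+\tfrac18R_2=U_TS+\tfrac1{12}(U_{XX}S_X-U_XS_{XX}),\\
&4(Q+XU)-\tfrac32TR_2+\tfrac7{96}R_4=S_{XX}+8US.
\end{align*}
Since $S\equiv0$, they reduce to
\[
Q_X=U,\qquad R_2=-8Q_T,\qquad \tfrac7{384}R_4=-(Q+XU)-3TQ_T.
\]
We apply $\cL=\partial_X^3+8U\partial_X+4U_X$ to the last two equations.
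From $Q_X=U$ and $\cL U=-12U_T$ we get $\cL(Q+XU)=4\Phi_1$ and
$\cL Q_T=2\Phi_2$. By (\ref{lenard}), $\cL R_2=10K_2$ and $\cL R_4=18K_4$.
Hence
\[
-\tfrac14K_2=\tfrac25\Phi_2,\qquad
-\tfrac1{192}K_4=\tfrac4{63}\Phi_1+\tfrac2{21}T\Phi_2.
\]
Inserting these into (\ref{taylor}) gives (\ref{main}). \qed

\end{document}
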